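\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bp}{\mathbf p}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
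\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\title{Uniform BV bounds and turbulent scaling laws for multidimensional\\
scalar conservation laws with a degenerate noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider scalar conservation laws on $\T^d$ with viscosity $\nu$, a non-degenerate
polynomial flux and an additive white-in-time noise, which may act on only two Fourier modes.
We prove that, at large times, all moments of the total variation of the solution are bounded
independently of $\nu$ and of the initial value. No convexity is assumed, and the quantitative
estimate fails without noise. It follows that the scaling laws of one-dimensional Burgers
turbulence hold in every dimension, with matching upper and lower bounds. In the stationary
state the $W^{m,p}$ norm is of order $\nu^{-m+1/p}$, and in the inertial range the structure
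functions are of order $\ell^{\min(p,1)}$ and the energy spectrum is of order $\kappa^{-2}$.
Every invariant measure of the inviscid equation is carried by $BV\cap L^\infty$ and has the
same structure functions and spectrum.
\end{abstract}

\noindent\textbf{Keywords:} Stochastic conservation laws, Invariant measure, Total variation,
Structure functions, Regularization by noise

\section{Introduction and Main results}

\subsection{Introduction}

This paper concerns the small scales of the stochastic scalar conservation law
\begin{equation}\label{eq}
\mathrm du_t+\dv A(u_t)\dd t=\nu\Delta u_t\dd t+\mathrm d\eta_t,\qquad x\in\T^d,
\end{equation}
at large times and small viscosity $\nu$. The unknown $u_t$ is a real function with zero mean,
the flux $A:\R\to\R^d$ is a polynomial, and $\eta$ is a Wiener process in a finite-dimensional
space of smooth functions.

Equation \eqref{eq} is a basic model of turbulence. The noise supplies energy at scales of
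order one, viscosity removes it at very small scales, and one wants to describe the stationary
solution in between. The usual observables are the structure function $S_p(\ell)$, which is the
mean $p$-th power of an increment of $u$ over a distance $\ell$, and the energy spectrum
$E(\kappa)$. For the Burgers equation, that is $d=1$ and $A(u)=u^2/2$, the predictions of the
physics literature \cite{AFLV,BecKhanin} are
\begin{equation}\label{laws}
S_p(\ell)\asymp\ell^{\min(p,1)},\qquad E(\kappa)\asymp\kappa^{-2}
\qquad\text{for }\nu\lesssim \ell,\kappa^{-1}\ll1 .
\end{equation}

Under a convexity assumption the theory is well developed. E, Khanin, Mazel and Sinai
\cite{EKMS} constructed the invariant measure of the inviscid Burgers equation and described its
shocks. Building on work of Biryuk \cite{Biryuk}, Boritchev \cite{Bor13} proved \eqref{laws}
and sharp Sobolev estimates for $d=1$ and strongly convex fluxes; see also the book \cite{BK}.
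The results in several dimensions \cite{IK,Bor16} concern the potential Burgers system, which
comes from a convex Hamilton--Jacobi equation and is not of the form \eqref{eq}. In all these
works convexity gives a one-sided bound on the derivative, as in Oleinik's inequality
\cite{Oleinik}, and hence a bound on the total variation that does not depend on $\nu$.

For general fluxes the known results are about existence and uniqueness of the invariant
measure. When $\nu=0$, Debussche and Vovelle \cite{DV15} obtained existence for non-degenerate
fluxes of at most cubic growth, and uniqueness for at most quadratic growth. Their bounds give a
small fraction of a derivative. When $\nu>0$, Martel and Reygner \cite{MR} treated fluxes of
polynomial growth for $d=1$. Peng and Su \cite{PS}, whose paper is our starting point, proved
uniqueness for polynomial fluxes in every dimension under a H\"ormander-type condition on the
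forced modes. That condition does not involve $\nu$, which they stress in view of the turbulent
regime. Their estimates do depend on $\nu$, and the behaviour of the invariant measure as
$\nu\to0$ is not addressed there. To our knowledge, neither \eqref{laws} nor a bound on the total
variation of the stationary solution uniform in $\nu$ was known for the non-degenerate equation
in dimension $d\ge2$.

The obstacle is already present without noise. If $d\ge2$, then for every value $\xi$ there is
a direction orthogonal to $A''(\xi)$, and small waves around $\xi$ in that direction steepen
very slowly. The smoothing effect of Lions, Perthame and Tadmor \cite{LPT} is therefore limited
to a fraction of a derivative, at most $1/d$; see \cite{DW,Junca}. Gess and Souganidis
\cite{GS} showed that a noise placed in the flux improves the known fractional exponents. We
show that an \emph{additive} noise restores the full derivative in the long run.

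Here is the mechanism. Let $\cL w=\partial_tw+\dv(A'(u)w)-\nu\Delta w$ be the linearised
operator. Its evolution is a contraction in $L^1$. In the absence of forcing,
\begin{equation}\label{two}
\cL\,\partial_iu=0,\qquad \cL\,1=A''(u)\cdot\nabla u .
\end{equation}
For the Burgers equation this gives $\cL(t\partial_xu-1)=0$, and so a bound on the total
variation. This is the infinitesimal form of the symmetry arguments of B\'enilan and Crandall
\cite{BC}. In several dimensions \eqref{two} can only control the derivative along $A''(u)$.
However, with positive probability the noise makes a large and fast excursion. It then drags the
solution through a wide range of values at every point, and the vectors $A''(u)$ met on the way
span $\R^d$. Combining the identities \eqref{two} with suitable weights, we show that such an
excursion halves the total variation, up to an additive constant, however rough the solution is.
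Three difficulties have to be overcome.
\begin{itemize}
\item[(1)] The solution contains shocks of order one, so $A''(u)$ is not known accurately. We
measure gradients in an anisotropic norm adapted to the size of the excursion. In that norm the
resulting error is small.
\item[(2)] The weights depend on $x$ and do not commute with $\nu\Delta$, and the commutator
does not vanish as $\nu\to0$. We control it by a gradient estimate for the dual equation.
\item[(3)] Suitable excursions are rare. Between them the total variation must grow only
additively, and the amplitude of the solution must stay bounded uniformly in $\nu$. The first
fact comes from It\^o's formula for the area of the graph. For the second we combine velocity
averaging, in the form used in \cite{BD,DV15}, with De Giorgi's iteration. That iteration was
applied to conservation laws by Silvestre \cite{Sil}, and to parabolic stochastic equations in
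\cite{HWW}.
\end{itemize}
Once the total variation is bounded, the scaling laws are derived along the lines of
\cite{Biryuk,Bor13}, together with a coarse-grained energy balance as in \cite{CET}.

\subsection{Main results}

Let $\T^d=\R^d/2\pi\Z^d$ carry the Lebesgue measure normalised to one. The flux and the noise are
\[
A(u)=\sum_{j=0}^{\Bbbk}c_ju^j,\quad c_j\in\R^d,\ \Bbbk\ge2,
\qquad\qquad \eta_t=\sum_{j=1}^{\mathbb U}q_jW_j(t),
\]
where $W=(W_j)$ is a standard Brownian motion in $\R^{\mathbb U}$ with filtration
$(\mathscr F_t)$, and the $q_j\in C^\infty(\T^d)$ have zero mean. The following condition is
assumed throughout.

\begin{condition}\label{cond}
(a) The vectors $c_2,\dots,c_\Bbbk$ span $\R^d$.
(b) The function $G^2=\sum_jq_j^2$ has no zero.
\end{condition}

For polynomial fluxes, (a) is the usual non-degeneracy condition of \cite{LPT,DV15}. Part (b)
holds as soon as $\sin(k\cdot x)$ and $\cos(k\cdot x)$ are forced for one $k\ne0$. In
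particular it holds for the noises of \cite{PS}, and no H\"ormander-type condition is needed.

Unless stated otherwise, $\nu\in(0,1]$ and $u_0$ is smooth with zero mean. Equation \eqref{eq}
then has a unique global solution, which is smooth in $x$ (see Section \ref{ss:apriori}).
\emph{Constants never depend on $\nu$ or $u_0$.}

\subsubsection{The first main result}

\begin{theorem}\label{thm:BV}
There is $\gamma>0$, and for every $r\ge1$ there is $C_r$, such that for all $\nu\in(0,1]$, all
$u_0$ and all $t\ge1$,
\begin{align}
\E\sup_{s\in[t,t+1]}\|u_s\|_{L^\infty}^r&\le C_r,\label{supbound}\\
\E\sup_{s\in[t,t+1]}\|\nabla u_s\|_{L^1}^r
&\le C_r+C_re^{-\gamma t}\big(\|\nabla u_0\|_{L^1}+\|u_0\|_{L^\infty}^{\Bbbk}\big)^r.
\label{BVbound}
\end{align}
\end{theorem}

We state three propositions and then deduce the theorem. By a Euclidean norm on $\R^d$ we mean
the norm of an inner product. For such a norm $\Gamma$ put
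\[
V_\Gamma(u)=\int_{\T^d}\Gamma(\nabla u)\dd x,\qquad
\cV_\Gamma(u)=\int_{\T^d}\sqrt{1+\Gamma(\nabla u)^2}\dd x ,
\]
so that $V_\Gamma\le\cV_\Gamma\le1+V_\Gamma$.

\begin{proposition}[Amplitude]\label{prop:sup}
The estimate \eqref{supbound} holds.
\end{proposition}

\begin{proposition}[Additive growth]\label{prop:growth}
For every Euclidean norm $\Gamma$ there is a constant $C_\Gamma$ with the following property. For
each solution there is a continuous martingale $\cM$ with
$\mathrm d\langle\cM\rangle_t\le C_\Gamma\dd t$ such that
\[
\cV_\Gamma(u_t)\le\cV_\Gamma(u_s)+C_\Gamma\int_s^t\big(1+\|u_{s'}\|_{L^\Bbbk}^\Bbbk\big)\dd s'
+\cM_t-\cM_s,\qquad 0\le s\le t .
\]
\end{proposition}

\begin{proposition}[Contraction]\label{prop:contr}
For every $R\ge1$ there are a Euclidean norm $\Gamma$, numbers $\tau\in(0,1]$ and $C_*$, and a
Borel set $\Omega_*\subset C([0,\tau];\R^{\mathbb U})$ of positive Wiener measure, all
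independent of $\nu$, such that
\[
\|u_0\|_{L^\infty}\le R\ \text{ and }\ W|_{[0,\tau]}\in\Omega_*
\quad\Longrightarrow\quad \cV_\Gamma(u_\tau)\le\tfrac12\cV_\Gamma(u_0)+C_* .
\]
\end{proposition}

These are proved in Sections \ref{s:sup}, \ref{ss:apriori} and \ref{s:contr}, respectively.

\begin{proof}[Proof of Theorem \ref{thm:BV}]
Only \eqref{BVbound} remains. By Proposition \ref{prop:sup} there is $R\ge1$ such that
$\PP(\|u_1\|_{L^\infty}\le R)\ge1/2$ for all $\nu$ and $u_0$. Take $\Gamma,\tau,C_*,\Omega_*$
from Proposition \ref{prop:contr}, and let $p_*$ be the Wiener measure of $\Omega_*$. Put
\[
X_n=\cV_\Gamma(u_{2n}),\qquad
Y_n=C_\Gamma\int_{2n}^{2n+2}\big(1+\|u_t\|_{L^\Bbbk}^\Bbbk\big)\dd t
+2\sup_{t\in[2n,2n+2]}|\cM_t-\cM_{2n}| .
\]
By Proposition \ref{prop:growth},
\begin{equation}\label{block}
\cV_\Gamma(u_t)\le\cV_\Gamma(u_s)+Y_n\qquad\text{for }2n\le s\le t\le 2n+2 .
\end{equation}
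The Burkholder--Davis--Gundy inequality and Proposition \ref{prop:sup} give
$\|Y_n\|_{L^r(\Omega)}\le C_r$ for $n\ge1$. For $n=0$ we use Lemma \ref{lem:Lp} below instead,
and get $\|Y_0\|_{L^r(\Omega)}\le C_r(1+\|u_0\|_{L^\infty}^\Bbbk)$.

Let $E_n$ be the event that $\|u_{2n+1}\|_{L^\infty}\le R$ and that the path
$W(2n+1+\cdot)-W(2n+1)$ on $[0,\tau]$ lies in $\Omega_*$. By the Markov property,
$\PP(E_n\mid\mathscr F_{2n})\ge p_*/2$. On $E_n$ we apply Proposition \ref{prop:contr} on
$[2n+1,2n+1+\tau]$, and \eqref{block} before and after this interval. Off $E_n$ we apply only
\eqref{block}. This gives
\[
X_{n+1}\le\big(1-\tfrac12\one_{E_n}\big)X_n+2Y_n+C_* .
\]
Since $\E[(1-\frac12\one_{E_n})^r\mid\mathscr F_{2n}]\le1-p_*/4$, Minkowski's inequality yields
\[
\|X_{n+1}\|_{L^r(\Omega)}\le(1-p_*/4)^{1/r}\|X_n\|_{L^r(\Omega)}+2\|Y_n\|_{L^r(\Omega)}+C_* .
\]
We iterate, and use \eqref{block} for the intermediate times. As $\Gamma$ is equivalent to the
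standard norm, \eqref{BVbound} follows with $e^{-2\gamma}=1-p_*/4$.
\end{proof}

\begin{example}\label{ex}
Condition \ref{cond} holds for the multidimensional Burgers flux
$A(u)=(u^2,u^3,\dots,u^{d+1})$, with noise acting on $\sin x_i$ and $\cos x_i$, $1\le i\le d$.

The noise is responsible for \eqref{BVbound}. Take this flux with $d=2$, no noise, and
$u_0=N^{-3/4}\sin(Nx_2)$. The inviscid solution is classical up to time $N^{1/2}/3$, and until
then its total variation equals $\frac2\pi N^{1/4}$. Let first $\nu\to0$ and then $N\to\infty$.
At $t=N^{1/2}/4$ the left side of \eqref{BVbound} tends to infinity, while the right side stays
bounded.
\end{example}

\subsubsection{The second main result}

For $\nu>0$, equation \eqref{eq} has an invariant probability measure on the zero-mean Sobolev
space $H^{\mathfrak n}$, $\mathfrak n=\lfloor d/2+1\rfloor$. See \cite[Appendix A]{PS}; this
also follows from Theorem \ref{thm:BV} and Lemma \ref{lem:higher} by the Krylov--Bogoliubov
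argument. Let $u$ be a random function whose law is such a measure. Write
$D_hu=u(\cdot+h)-u$, let $\mathrm de$ be the uniform probability on $\Sph$, and for $M>1$ set
\[
S_p(\ell)=\E\int_{\Sph}\int_{\T^d}|D_{\ell e}u|^p\dd x\dd e,\qquad
E(\kappa)=\frac1\kappa\sum_{\kappa/M\le|k|\le M\kappa}\E|\hat u(k)|^2 .
\]
The notation $X\asymp Y$ means $C^{-1}Y\le X\le CY$. The constant may depend on $m,p,r$, but not
on $\nu,\ell,\kappa$ or the choice of the invariant measure.

\begin{theorem}\label{thm:scaling}
There are $\ell_0>0$ and $M>1$ such that the following holds for every $\nu\in(0,1]$ and every
invariant measure.
\begin{itemize}
\item[(i)] For all integers $m\ge1$, all $1\le p\le\infty$ and all $r>0$,
\[
\big(\E\|\nabla^mu\|_{L^p}^r\big)^{1/r}\asymp\nu^{-m+1/p}.
\]
\item[(ii)] For $0<\ell\le\ell_0$,
\[
S_p(\ell)\asymp
\begin{cases}
\ell^p,&0<p\le1,\\
\ell,&p\ge1\text{ and }\ell\ge\nu,\\
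\ell^p\nu^{1-p},&p\ge1\text{ and }\ell\le\nu .
\end{cases}
\]
\item[(iii)] For $\ell_0^{-1}\le\kappa\le\nu^{-1}$ we have $E(\kappa)\asymp\kappa^{-2}$.
\end{itemize}
\end{theorem}

Thus \eqref{laws} holds in every dimension, without logarithmic losses, and the dissipation
scale is exactly $\nu$. The bounds survive at $\nu=0$, where \eqref{eq} is understood in the
kinetic sense of \cite{DV10,DV15} on the space $L^1_0$ of integrable functions with zero mean.
For $u\in BV$ we keep the notation $\|\nabla u\|_{L^1}$ for the total variation.

\begin{corollary}\label{cor:inviscid}
The invariant measures for $\nu\in(0,1]$ form a tight family on $L^1_0$, and their limit points
as $\nu\to0$ are invariant for the inviscid equation. Every invariant measure of the inviscid
equation is carried by $BV\cap L^\infty$ and satisfies
\[
\E\big(\|u\|_{L^\infty}+\|\nabla u\|_{L^1}\big)^r\le C_r,\qquad
S_p(\ell)\asymp\ell^{\min(p,1)},\qquad E(\kappa)\asymp\kappa^{-2}
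\]
for all $r\ge1$, $p>0$, $0<\ell\le\ell_0$ and $\kappa\ge\ell_0^{-1}$.
\end{corollary}

\begin{remark}
The space $BV$ cannot be replaced by $W^{1,1}$. For $u\in W^{1,1}\cap L^\infty$ one has
$\|D_hu\|_{L^2}^2=o(|h|)$. If the measure were carried by $W^{1,1}$, dominated convergence would
give $S_2(\ell)=o(\ell)$.

Some non-degeneracy of the flux is also needed. If $k\in\Z^d\setminus\{0\}$ is orthogonal to
$c_2,\dots,c_\Bbbk$, then $\hat u_t(k)$ is an Ornstein--Uhlenbeck process with stationary second
moment $\sum_j|\hat q_j(k)|^2/(2\nu|k|^2)$. This is unbounded as $\nu\to0$ when the mode is
forced. We make no claim about fluxes that violate Condition \ref{cond}(a) only in irrational
directions, which are allowed in \cite{PS}.
\end{remark}

\subsection{Organization of this paper}

Section \ref{s:pre} collects the basic estimates and proves Proposition \ref{prop:growth}.
Section \ref{s:sup} proves Proposition \ref{prop:sup}. Section \ref{s:contr}, which is the core
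of the paper and can be read right after Section \ref{s:pre}, proves Proposition
\ref{prop:contr}. Theorem \ref{thm:scaling} is proved in Section \ref{s:scaling}, and Corollary
\ref{cor:inviscid} in Appendix \ref{app}.

\section{Preliminaries}\label{s:pre}

\subsection{Notation}

We write $a=A'$, so that $a'(\xi)=\sum_{j\ge2}j(j-1)c_j\xi^{j-2}$. Integrals without a domain
are over $\T^d$, the measure of $B\subset\T^d$ is $|B|$, and
$\hat f(k)=\int fe^{-ik\cdot x}\dd x$. We put
$\|f\|_{C^m}=\sum_{i\le m}\|\nabla^if\|_{L^\infty}$. The letters $c,C$ denote positive constants
that depend on $d$, $A$, $(q_j)$ and the exponents under consideration. We use the heat kernel
bound $\|\nabla e^{\nu t\Delta}f\|_{L^p}\le C(\nu t)^{-1/2}\|f\|_{L^p}$, $1\le p\le\infty$,
without comment.

The function $-u$ solves \eqref{eq} with flux $-A(-\,\cdot)$ and noise $-\eta$, which again
satisfy Condition \ref{cond}. Hence every upper bound proved for $u$ also holds for $-u$.

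\subsection{A priori estimates of the solutions}\label{ss:apriori}

For $\Phi\in C^2(\R)$, It\^o's formula gives
\begin{equation}\label{entropy}
\mathrm d\int\Phi(u_t)\dd x=\int\Phi''(u_t)\Big(\tfrac12G^2-\nu|\nabla u_t|^2\Big)\dd x\dd t
+\sum_j\int\Phi'(u_t)q_j\dd x\dd W_j .
\end{equation}
By approximation this also holds for $\Phi(u)=(u-\lambda)_+^2$, with
$\Phi''(u)=2\cdot\one_{u>\lambda}$. For $p\ge2$ put
\[
y_p(t)=\E\int(1+u_t^2)^{p/2}\dd x .
\]

\begin{lemma}\label{lem:Lp}
For $p\ge2$, $0\le s\le t\le s+2$ and $\rho>0$,
\begin{gather}
y_p(t)+\nu\,\E\int_s^t\!\!\int(1+u^2)^{p/2-1}|\nabla u|^2\dd x\dd s'\le C_py_p(s),
\label{Lp}\\
\PP\Big(\sup_{s'\in[s,t]}\|u_{s'}\|_{L^p}^p\ge\rho\Big)\le C_py_p(s)/\rho .\label{weak}
\end{gather}
\end{lemma}

\begin{proof}
For $\Phi=(1+u^2)^{p/2}$, the second derivative lies between $p$ and $p(p-1)$ times
$(1+u^2)^{p/2-1}$. So \eqref{Lp} follows from \eqref{entropy} by localisation and Gronwall's
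lemma. Stopping when $\int\Phi(u)$ reaches $\rho$ gives \eqref{weak}.
\end{proof}

Global well-posedness is proved in \cite[Proposition 1.4]{PS} for trigonometric noise. For
general smooth $q_j$ the argument is standard. The function $v=u-\eta$ solves, path by path,
\begin{equation}\label{veq}
\partial_tv+\dv A(v+\eta)=\nu\Delta v+\nu\Delta\eta .
\end{equation}
This equation is locally well posed for continuous data. Its solutions are smooth in $x$ for
$t>0$, and up to $t=0$ for smooth data, as long as they stay bounded. By \eqref{weak}, $A(u)$
stays bounded in $L^{d+1}$ up to a possible blow-up time. Duhamel's formula then bounds $v$ in
$L^\infty$, so there is no blow-up.

\begin{proof}[Proof of Proposition \ref{prop:growth}]
Let $\bp=\nabla u$ and $\Phi(\bp)=\sqrt{1+\Gamma(\bp)^2}$. This function is convex, its first
two derivatives are bounded, and $\Phi-\bp\cdot\nabla\Phi=1/\Phi$. We have
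\[
\mathrm d\bp=\big(-(a(u)\cdot\nabla)\bp-(a'(u)\cdot\bp)\,\bp+\nu\Delta\bp\big)\dd t
+\sum_j\nabla q_j\dd W_j .
\]
It\^o's formula and an integration by parts give
\begin{align*}
\mathrm d\cV_\Gamma(u)=\int\Big(\frac{a'(u)\cdot\bp}{\Phi(\bp)}
&-\nu\sum_i\nabla^2\Phi(\partial_i\bp,\partial_i\bp)
+\frac12\sum_j\nabla^2\Phi(\nabla q_j,\nabla q_j)\Big)\dd x\dd t\\
&+\sum_j\int\nabla\Phi\cdot\nabla q_j\dd x\dd W_j .
\end{align*}
The first integrand is at most $C_\Gamma|a'(u)|$, the second is non-positive, and the others are
bounded.
\end{proof}

\subsection{The linearised equation}

Along a solution, let $\cL w=\partial_tw+\dv(a(u)w)-\nu\Delta w$. The functions below are smooth
in $x$, with $x$-derivatives continuous in time.

\begin{lemma}\label{lem:dual}
Let $\tau\le1$ and $B\ge1$, and suppose that $|a(u)|\le B$ on $[0,\tau]\times\T^d$. If
$\cL w=f+\nu\dv g$ there, then
\[
\|w_\tau\|_{L^1}\le\|w_0\|_{L^1}+\int_0^\tau\|f_t\|_{L^1}\dd t
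+CB\sqrt\tau\,\sup_{t\le\tau}\|g_t\|_{L^1}.
\]
\end{lemma}

\begin{proof}
Let $\phi$ solve $\partial_t\phi+a(u)\cdot\nabla\phi+\nu\Delta\phi=0$, with a smooth terminal
value satisfying $|\phi_\tau|\le1$. Then $|\phi|\le1$ by the maximum principle. For
$t<t'\le\tau$ put $y=\sup_{t\le s<t'}\sqrt{\nu(t'-s)}\,\|\nabla\phi_s\|_{L^\infty}$. Duhamel's
formula, started at $t'$, gives
\[
y\le C+CBy\sup_{t\le s<t'}\sqrt{\nu(t'-s)}\int_s^{t'}
\frac{\mathrm ds'}{\nu\sqrt{(s'-s)(t'-s')}}\le C+CBy\sqrt{(t'-t)/\nu}.
\]
So $y\le C$ if $t'-t\le c\nu/B^2$. Taking $t'=\min(\tau,t+c\nu/B^2)$ we obtain
\[
\nu\|\nabla\phi_t\|_{L^\infty}\le C\big(B+(\tau-t)^{-1/2}\big).
\]
Now integrate
$\frac{\mathrm d}{\mathrm dt}\int w\phi=\int f\phi-\nu\int g\cdot\nabla\phi$ over $[0,\tau]$,
and take the supremum over $\phi_\tau$.
\end{proof}

Differentiating \eqref{veq}, we find
\begin{equation}\label{gradv}
\cL\,\partial_iv=F_i,\qquad F_i:=\nu\Delta\partial_i\eta-\dv\big(a(u)\partial_i\eta\big).
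\end{equation}
If $|u|$ and $\|\eta\|_{C^3}$ are bounded, then $|F|\le C(1+|\nabla v|)$, with $C$ depending on
these bounds.

\begin{lemma}\label{lem:short}
Let $R,B\ge1$ and let $\Gamma$ be a Euclidean norm. There is $\tau_0\in(0,1]$, independent of
$\nu$, with the following property. If $\tau\le\tau_0$, $\|u_0\|_{L^\infty}\le R$ and
$\sup_{t\le\tau}\|\eta_t\|_{C^3}\le B$, then for $t\le\tau$
\[
\|v_t\|_{L^\infty}\le R+1,\qquad V_\Gamma(v_t)\le2V_\Gamma(u_0)+1 .
\]
\end{lemma}

\begin{proof}
Write \eqref{veq} as
$\partial_tv+a(u)\cdot\nabla v-\nu\Delta v=\nu\Delta\eta-a(u)\cdot\nabla\eta$. As long as
$|v|\le R+1$, the right side is bounded by a constant $C_{R,B}$, and the maximum principle gives
$|v_t|\le R+C_{R,B}t$. This proves the first bound for small $\tau_0$.

A Euclidean norm is an average of absolute values of linear forms. Applying Lemma
\ref{lem:dual}, with $g=0$, to each linear form of $\nabla v$, we get from \eqref{gradv}
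\[
V_\Gamma(v_t)\le V_\Gamma(u_0)+\int_0^t\!\!\int\Gamma(F)\dd x\dd s
\le V_\Gamma(u_0)+C_{R,B,\Gamma}\int_0^t\big(1+V_\Gamma(v_s)\big)\dd s .
\]
Gronwall's lemma gives the second bound.
\end{proof}

\section{Proof of Proposition \ref{prop:sup}}\label{s:sup}

\subsection{An averaging estimate}

Fix a smooth $\psi_0$ with integral one, positive on $(0,1)$ and zero elsewhere. For an interval
$I=[\lambda,\lambda+\delta]$ put
\[
\psi_I(\xi)=\frac1\delta\psi_0\Big(\frac{\xi-\lambda}\delta\Big),\qquad
\Psi_I(u)=\int_{-\infty}^u\psi_I(\xi)\dd\xi,\qquad
|k|_I^2=\sum_{i=1}^{\Bbbk-1}\Big(\frac{\delta^i}{i!}\,k\cdot a^{(i)}(\lambda)\Big)^2 .
\]
The terms of the last sum are the squared non-constant coefficients of the polynomial
$z\mapsto k\cdot a(\lambda+\delta z)$. Hence, with constants depending only on $\Bbbk$,
\begin{equation}\label{normI}
|k|_I\asymp\osc_I(k\cdot a),\qquad \delta\sup_{\xi\in I}|k\cdot a'(\xi)|\le C|k|_I,
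\qquad k\in\R^d .
\end{equation}
We use Remez's inequality \cite{BE} in the form $\sup_I|P|\le(4|I|/|B|)^n\sup_B|P|$, valid for
polynomials $P$ of degree at most $n$ and measurable sets $B\subset I$.

Suppose $I\subset[-L,L]$ with $L\ge1$. By Condition \ref{cond}(a),
$\osc_{[-L,L]}(k\cdot a)\ge c\max_{j\ge2}|k\cdot c_j|L^{j-1}\ge cL|k|$. Remez's inequality then
gives
\begin{equation}\label{lowerI}
|k|_I\ge cL(\delta/L)^{\Bbbk-1}|k| .
\end{equation}
In particular $|\cdot|_I$ is a Euclidean norm. The same inequality gives, for $k\ne0$, $z\in\R$
and $\eps>0$,
\begin{equation}\label{sublevel}
\big|\{\xi\in I:|k\cdot a(\xi)-z|\le\eps\}\big|\le C\delta\,(\eps/|k|_I)^{1/(\Bbbk-1)} .
\end{equation}
Finally, set
\[
\theta=\frac1{4(\Bbbk-1)},\qquad
\cE_I(t)=\int\one_{u_t>\lambda}\Big(1+\frac{1+\nu|\nabla u_t|^2}{\delta^2}\Big)\dd x .
\]

\begin{lemma}\label{lem:avg}
Let $\Lambda\ge1$, $t_0\ge0$ and $t_1\ge t_0+\Lambda^{-3/4}$, and let $\sigma$ be a stopping
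time. Then, with $C$ independent of these and of $I$,
\[
\E\int_{t_0+\Lambda^{-3/4}}^{t_1}\one_{t<\sigma}
\sum_{|k|_I\ge\Lambda}\big|\widehat{\Psi_I(u_t)}(k)\big|^2\dd t
\le C\Lambda^{-\theta}\,\E\int_{t_0}^{t_1}\one_{t<\sigma}\,\cE_I(t)\dd t .
\]
\end{lemma}

\begin{proof}
Fix a smooth $\varphi$ supported in $[1/2,4]$ and equal to one on $[1,2]$, and define $\varrho$ by
$\hat\varrho(k)=\varphi(|k|_I/\Lambda)$. It suffices to prove the estimate with the sum replaced
by $\|\varrho*\Psi_I(u_t)\|_{L^2}^2$, because we can then add the estimates for
$\Lambda,2\Lambda,4\Lambda,\dots$ Put $\tau=\Lambda^{-3/4}$.

\emph{Step 1: the kernel.} By Poisson summation and a linear change of variables,
$\|\varrho\|_{L^1}\le C$ and
$\|b\cdot\nabla\varrho\|_{L^1}\le C\Lambda\sup_{k\in\R^d\setminus\{0\}}|b\cdot k|/|k|_I$ for
$b\in\R^d$. Let
\[
\Theta_s(z,\xi)=\psi_I(\xi)\,(e^{\nu s\Delta}\varrho)(z-sa(\xi)),\qquad 0\le s\le\tau .
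\]
By \eqref{normI}, and since $1+s\Lambda\le2\Lambda^{1/4}$,
\begin{equation}\label{kernel}
\sup_\xi\|\Theta_s(\cdot,\xi)\|_{L^1}\le\frac C\delta,\quad
\sup_\xi\|\partial_\xi\Theta_s(\cdot,\xi)\|_{L^1}\le\frac{C\Lambda^{1/4}}{\delta^2},\quad
\Big\|\sup_\xi|\Theta_s(\cdot,\xi)|\Big\|_{L^1}\le\frac{C\Lambda^{1/4}}\delta .
\end{equation}
The third bound follows from the second by integration over $\xi\in I$.

\emph{Step 2: Duhamel's formula.} For a smooth function $h(r,y,\xi)$ supported in $\xi\in I$,
It\^o's formula and integration by parts give
\begin{align*}
\mathrm d\int\!\!\int_\lambda^{u_r(y)}h\dd\xi\dd y
={}&\int\!\!\int_\lambda^{u_r(y)}(\partial_r+a(\xi)\cdot\nabla_y+\nu\Delta_y)h\dd\xi\dd y\dd r\\
&+\int\partial_\xi h(r,y,u_r)\big(\tfrac12G^2-\nu|\nabla u_r|^2\big)\dd y\dd r
+\sum_j\int h(r,y,u_r)q_j\dd y\dd W_j .
\end{align*}
The first term on the right vanishes for $h=\Theta_{t-r}(x-y,\xi)$. Thus, for $t\ge t_0+\tau$
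and $0\le s\le\tau$, we have $g:=\varrho*\Psi_I(u_t)=J_1+J_2+J_3$, where
\begin{align*}
J_1(x)&=\int\!\!\int_I\Theta_s(x-y,\xi)\one_{u_{t-s}(y)>\xi}\dd\xi\dd y,\\
J_2(x)&=\int_{t-s}^t\int\partial_\xi\Theta_{t-r}(x-y,u_r(y))
\big(\tfrac12G^2-\nu|\nabla u_r|^2\big)(y)\dd y\dd r,\\
J_3(x)&=\sum_j\int_{t-s}^t\int\Theta_{t-r}(x-y,u_r(y))q_j(y)\dd y\dd W_j(r).
\end{align*}
Since $|g|\le C$, taking the inner product with $g$ gives
\begin{equation}\label{split}
\|g\|_{L^2}^2\le2\|J_1\|_{L^2}^2+C\|J_2\|_{L^1}+2\|J_3\|_{L^2}^2 .
\end{equation}
We multiply by $\one_{t<\sigma}$, take expectations, average over $s\in[0,\tau]$ and integrate
over $t\in[t_0+\tau,t_1]$.

\emph{Step 3: the terms $J_2$ and $J_3$.} On $\{t<\sigma\}$ we may insert $\one_{r<\sigma}$ in
both time integrals. By \eqref{kernel}, the integrand of $J_3$, as a function of $x$, has $L^1$
norm at most $C\delta^{-1}|\{u_r>\lambda\}|$ and $L^\infty$ norm at most
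$C\delta^{-1}\Lambda^{1/4}$. It\^o's isometry, and the second bound of \eqref{kernel} for $J_2$,
give
\[
\E\big[\one_{t<\sigma}\big(\|J_2\|_{L^1}+\|J_3\|_{L^2}^2\big)\big]
\le C\Lambda^{1/4}\,\E\int_{t-\tau}^t\one_{r<\sigma}\cE_I(r)\dd r .
\]
Integration in $t$ produces the factor $\tau\Lambda^{1/4}=\Lambda^{-1/2}\le\Lambda^{-\theta}$.

\emph{Step 4: the term $J_1$.} Change variables from $t$ to $r=t-s$, and use
$\one_{t<\sigma}\le\one_{r<\sigma}$. For fixed $r$, let $f_k(\xi)$ be the $k$-th Fourier
coefficient of $\psi_I(\xi)\one_{u_r>\xi}$. Then
\[
|\hat J_1(k)|\le|\hat\varrho(k)|\,\Big|\int_If_k(\xi)e^{-isk\cdot a(\xi)}\dd\xi\Big| .
\]
Bound $\one_{[0,\tau]}(s)$ by $e^{1-|s|/\tau}$ and integrate over $s\in\R$. Schur's test and
\eqref{sublevel} give, for $|k|_I\ge\Lambda/2$,
\[
\frac1\tau\int_0^\tau|\hat J_1(k)|^2\dd s
\le C\int_I\!\int_I\frac{|f_k(\xi)||f_k(\xi')|\dd\xi\dd\xi'}
{1+\tau^2\big(k\cdot a(\xi)-k\cdot a(\xi')\big)^2}
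\le C\delta(\tau\Lambda)^{-1/(\Bbbk-1)}\int_I|f_k|^2\dd\xi .
\]
For the other $k$ we have $\hat J_1(k)=0$. By Parseval's identity,
$\sum_k\int_I|f_k|^2\le C\delta^{-1}|\{u_r>\lambda\}|$. So
$\tau^{-1}\int_0^\tau\|J_1\|_{L^2}^2\dd s\le C\Lambda^{-\theta}\cE_I(r)$. Together with
\eqref{split} and Step 3, this proves the lemma.
\end{proof}

\subsection{Moments independent of the initial value}

\begin{lemma}\label{lem:moments}
For $p\ge3$ and $t\ge1/2$ we have $y_p(t)\le C_p$.
\end{lemma}

\begin{proof}
Let $s\ge0$ and $0<\tau\le1/2$. For $R\in\{1,2,4,\dots\}$ write $\Psi_R=\Psi_{[R,10R]}$. By
\eqref{lowerI} there is $c_0>0$ such that $|k|_{[R,10R]}\ge c_0R$ for all
$k\in\Z^d\setminus\{0\}$. Let $R_0$ be the least such $R$ with $c_0R\ge\tau^{-4/3}$. For
$R\ge R_0$, Lemma \ref{lem:avg} with $\Lambda=c_0R$ and $\sigma=\infty$ gives
\begin{multline}\label{poinc}
\E\int_{s+\tau}^{s+2\tau}\!\!\iint\big|\Psi_R(\pm u_t(x))-\Psi_R(\pm u_t(y))\big|^2
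\dd x\dd y\dd t\\
\le CR^{-\theta}\,\E\int_s^{s+2\tau}\!\!\int\one_{|u|>R}
\big(1+R^{-2}\nu|\nabla u|^2\big)\dd x\dd t .
\end{multline}
We claim that for all real $\alpha,\beta$,
\begin{equation}\label{pointwise}
|\alpha-\beta|^p\le CR_0^p+C\sum_{R\ge R_0}\sum_\pm R^p\,
|\Psi_R(\pm\alpha)-\Psi_R(\pm\beta)|^2 .
\end{equation}
By symmetry we may assume $\alpha\ge|\beta|$, and the case $\alpha<4R_0$ is trivial. Otherwise
choose $R\ge R_0$ with $4R\le\alpha<8R$. Since $\Psi_R$ is non-decreasing and $\Psi_R'\ge c/R$ on
$[2R,8R]$, we have
$\Psi_R(\alpha)-\Psi_R(\beta)\ge cR^{-1}\min(\alpha-\beta,\alpha/2)\ge cR^{-1}(\alpha-\beta)/4$.
As $\alpha-\beta\le16R$, the claim follows.

Because $u_t$ has zero mean, $\|u_t\|_{L^p}^p\le\iint|u_t(x)-u_t(y)|^p\dd x\dd y$. We combine
this with \eqref{pointwise} and \eqref{poinc}, sum the geometric series in $R$, and apply
\eqref{Lp} with exponent $p-\theta>2$. The result is
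\[
\int_{s+\tau}^{s+2\tau}y_p(t)\dd t\le CR_0^p+Cy_{p-\theta}(s)
\le C\tau^{-4p/3}+Cy_p(s)^{\rho},\qquad \rho=1-\theta/p<1 .
\]
By \eqref{Lp} again, and since $y_p\ge1$, we get $y_p(s+2\tau)\le C\tau^{-2p}y_p(s)^\rho$. With
$s=t/2$ and $\tau=t/4$ this reads
\[
\log y_p(t)\le C+2p\log(4/t)+\rho\log y_p(t/2),\qquad 0<t\le1 .
\]
We iterate, starting from $t=1/2$. As $y_p$ is bounded on $[0,1]$, we obtain
$\log y_p(1/2)\le C\sum_{i\ge0}\rho^i(1+i)$, which does not depend on $u_0$. The Markov property
gives the same bound at all later times.
\end{proof}

\subsection{The De Giorgi iteration}

\begin{proof}[Proof of Proposition \ref{prop:sup}]
By the Markov property and the symmetry $u\mapsto-u$, it suffices to prove that for every
$r\ge1$
\begin{equation}\label{tail}
\PP\Big(\sup_{[1,2]\times\T^d}u>2R\Big)\le C_rR^{-r},\qquad R\ge8 .
\end{equation}
Let $N\ge3d$ be a number to be chosen. For $j\ge0$ put
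\begin{gather*}
H_j=2^jR,\qquad\eps_j=H_j^{-N},\qquad\lambda_j=(2-2^{-j})R,\qquad t_j=1-2^{-j-1},\\
\cU_j(t)=\|(u_t-\lambda_j)_+\|_{L^2}^2,\qquad\sigma_j=\inf\{t\ge t_j:\cU_j(t)\ge\eps_j\}.
\end{gather*}
In Steps 1 and 2, $X\lesssim Y$ means $X\le CH_j^CY$ with $C$ independent of $j$, $R$ and $N$.

\emph{Step 1: the next level set.} Let $\delta=(\lambda_{j+1}-\lambda_j)/2$,
$I=[\lambda_j+\delta,\lambda_{j+1}]$ and $t_j'=(t_j+t_{j+1})/2$. For $t_j\le t<\sigma_j$,
Chebyshev's inequality gives $|\{u_t>\lambda_j+\delta\}|\lesssim\eps_j$. Apply \eqref{entropy}
with $\Phi=(u-\lambda_j-\delta)_+^2$ between the times $t_j$ and $\sigma_j\wedge2$, on the event
$\{\sigma_j>t_j\}$. This bounds the dissipation, and we get
\[
\E\int_{t_j}^2\one_{t<\sigma_j}\cE_I(t)\dd t\lesssim\eps_j .
\]
Take $\Lambda=\eps_j^{-1/(2d)}$, so that $\Lambda^{-3/4}\le H_j^{-1}\le t_j'-t_j$. By Lemma
\ref{lem:avg}, the modes with $|k|_I\ge\Lambda$ contribute $\lesssim\Lambda^{-\theta}\eps_j$ to
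$\E\int_{t_j'}^2\one_{t<\sigma_j}\|\Psi_I(u_t)\|_{L^2}^2\dd t$. By \eqref{lowerI}, the number of
remaining modes is $\lesssim\Lambda^d$. Each of them satisfies
$|\widehat{\Psi_I(u_t)}(k)|\lesssim\eps_j$ for $t_j\le t<\sigma_j$. Since $\Psi_I=1$ above
$\lambda_{j+1}$, we conclude that
\begin{equation}\label{gain}
\E\int_{t_j'}^2\one_{t<\sigma_j}\big|\{u_t>\lambda_{j+1}\}\big|\dd t
\lesssim\eps_j^{1+\theta_1},\qquad\theta_1=\frac\theta{2d}.
\end{equation}

\emph{Step 2: the next stopping time.} Fix $p\ge3$ with
$(1+\theta_1)(1-2/p)\ge1+\theta_1/2$. H\"older's inequality, \eqref{gain} and Lemma
\ref{lem:moments} give
$\E\int_{t_j'}^{t_{j+1}}\one_{t<\sigma_j}\cU_{j+1}\dd t\lesssim\eps_j^{1+\theta_1/2}$. So there
is a deterministic $s\in[t_j',t_{j+1}]$ with
$\E[\one_{s<\sigma_j}\cU_{j+1}(s)]\lesssim\eps_j^{1+\theta_1/2}$. On the event $\{s<\sigma_j\}$,
apply \eqref{entropy} with $\Phi=(u-\lambda_{j+1})_+^2$ between the times $s$ and
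$\sigma_j\wedge\sigma_{j+1}\wedge2$. With \eqref{gain} we obtain
\[
\eps_{j+1}\PP(\sigma_{j+1}\le2<\sigma_j)
\le\E\big[\one_{s<\sigma_j}\cU_{j+1}(s)\big]
+C\,\E\int_s^2\one_{t<\sigma_j}\big|\{u_t>\lambda_{j+1}\}\big|\dd t
\lesssim\eps_j^{1+\theta_1/2}.
\]

\emph{Step 3: conclusion.} Step 2 says that
$\PP(\sigma_{j+1}\le2<\sigma_j)\le C2^NH_j^{C-N\theta_1/2}$. Choose $N$ so large that the
exponent is at most $-r$. The sum of these probabilities over $j$ is then at most $C_rR^{-r}$.
Next, $\cU_0\le R^{2-p'}\|u\|_{L^{p'}}^{p'}$ with $p'=N+r+2$. So \eqref{weak} and Lemma
\ref{lem:moments} give $\PP(\sigma_0\le2)\le C_rR^{-r}$. Outside these events, $\sigma_j>2$ for
all $j$. Then $\|(u_t-2R)_+\|_{L^2}^2\le\eps_j$ for all $j$ and all $t\in[1,2]$, which means
$u\le2R$. This proves \eqref{tail}.
\end{proof}

\section{Proof of Proposition \ref{prop:contr}}\label{s:contr}

Fix $R\ge1$. We will choose first the size $K\ge R+2$ of the excursion, and then its duration
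$\tau$. In this section $C$ does not depend on $R$, $K$ or $\tau$, while $C_K$ may depend on $R$
and $K$ but not on $\tau$.

\subsection{The choice of the excursion and of the weights}

For $s\in[0,1]$ let
\[
\zeta(s,x)=\sum_{j=1}^{\mathbb U}s^jq_j(x).
\]
By Condition \ref{cond}(b), $\zeta(\cdot,x)$ is a non-constant polynomial for every $x$. So the
functions $1,\zeta(\cdot,x),\dots,\zeta(\cdot,x)^{\Bbbk-2}$ are linearly independent in
$L^2(0,1)$. Their Gram matrix is invertible and smooth in $x$. Taking the dual basis, we obtain
$\chi_2,\dots,\chi_\Bbbk\in C^\infty([0,1]\times\T^d)$ such that
\[
\int_0^1\chi_j(s,x)\,i(i-1)\zeta(s,x)^{i-2}\dd s=\one_{i=j},\qquad 2\le i,j\le\Bbbk .
\]
These functions do not depend on $K$. Define the vector fields
\[
\beta_j(s,x)=\int_0^s\chi_j(s',x)\,a'\big(K\zeta(s',x)\big)\dd s' .
\]
By construction,
\begin{equation}\label{ends}
\beta_j(0,x)=0,\qquad\beta_j(1,x)=K^{j-2}c_j\qquad\text{for all }x .
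\end{equation}
The norm we use is
\[
\Gamma(\bp)=\Big(\sum_{j=2}^\Bbbk\big(K^{j-2}c_j\cdot\bp\big)^2\Big)^{1/2}.
\]
By Condition \ref{cond}(a) it is a Euclidean norm, and $|\bp|\le C\Gamma(\bp)$. Its key property
is that
\begin{equation}\label{keynorm}
\big|\big(a'(\xi)-a'(K\zeta)\big)\cdot\bp\big|\le C\,\frac RK\,\Gamma(\bp)
\qquad\text{whenever }|\xi-K\zeta|\le R+2 .
\end{equation}
Indeed, the term $j=2$ of $a'$ is constant, and
$|\xi^{j-2}-(K\zeta)^{j-2}|\le CRK^{j-3}$ for $j\ge3$.

Let $\Omega_*$ be the set of paths of $W$ for which
\[
\sup_{t\le\tau}\|\eta_t-K\zeta(t/\tau,\cdot)\|_{C^3}\le1 .
\]
It contains a uniform neighbourhood of the path $t\mapsto(K(t/\tau)^j)_{j\le\mathbb U}$, which
starts at zero. So it has positive Wiener measure.

\subsection{The contraction of the total variation}

Assume that $\|u_0\|_{L^\infty}\le R$ and $W|_{[0,\tau]}\in\Omega_*$. Then
$\|\eta_t\|_{C^3}\le C_K$ on $[0,\tau]$. If $\tau$ is small in terms of $R$ and $K$, Lemma
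\ref{lem:short} gives, with $v=u-\eta$,
\begin{equation}\label{onevent}
|u_t-K\zeta(t/\tau,\cdot)|\le R+2,\qquad V_\Gamma(v_t)\le\bar V:=2V_\Gamma(u_0)+1,
\qquad t\le\tau .
\end{equation}
In particular $|u|\le C_K$.

Fix $j\in\{2,\dots,\Bbbk\}$ and put $\chi(t,x)=\tau^{-1}\chi_j(t/\tau,x)$ and
$\beta(t,x)=\beta_j(t/\tau,x)$. From now on $\zeta$ stands for $\zeta(t/\tau,x)$. Then
$\partial_t\beta=\chi\,a'(K\zeta)$, and $\|\beta(t,\cdot)\|_{C^2}\le C_K$. We apply $\cL$ to
\[
w=\beta\cdot\nabla v-\chi .
\]
Denote the components of $\beta$ by $\beta^i$. By \eqref{gradv} and the product rule,
\begin{align*}
\cL(\beta\cdot\nabla v)&=\chi\,a'(K\zeta)\cdot\nabla v+\beta\cdot F
+\sum_i\big(a(u)\cdot\nabla\beta^i+\nu\Delta\beta^i\big)\partial_iv
-2\nu\dv\Big(\sum_i\partial_iv\,\nabla\beta^i\Big),\\
\cL\chi&=\chi\,a'(u)\cdot\nabla v+\chi\,a'(u)\cdot\nabla\eta
+\partial_t\chi+a(u)\cdot\nabla\chi-\nu\Delta\chi .
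\end{align*}
The first terms on the two right sides are the only ones of size $\tau^{-1}|\nabla v|$, and they
almost cancel. More precisely, $\cL w=f+\nu\dv g$, where by \eqref{keynorm} and \eqref{onevent}
\[
|f|\le\Big(\frac{CR}{K\tau}+C_K\Big)\Gamma(\nabla v)+\frac{C_K}{\tau^2},
\qquad|g|\le C_K\Gamma(\nabla v).
\]
By \eqref{ends}, $w_0=-\chi(0,\cdot)$ and $w_\tau=K^{j-2}c_j\cdot\nabla v_\tau-\chi(\tau,\cdot)$.
Lemma \ref{lem:dual} and \eqref{onevent} therefore give
\[
\big\|K^{j-2}c_j\cdot\nabla v_\tau\big\|_{L^1}
\le\Big(\frac{CR}K+C_K\sqrt\tau\Big)\bar V+\frac{C_K}\tau .
\]
Summing over $j$, and using $u_\tau=v_\tau+\eta_\tau$, we arrive at
\[
V_\Gamma(u_\tau)\le\Big(\frac{CR}K+C_K\sqrt\tau\Big)\big(2V_\Gamma(u_0)+1\big)+\frac{C_K}\tau .
\]
Choose $K$ so that $CR/K\le1/8$, and then $\tau$ so that $C_K\sqrt\tau\le1/8$ and
\eqref{onevent} holds. Neither choice depends on $\nu$. Since
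$V_\Gamma\le\cV_\Gamma\le1+V_\Gamma$, Proposition \ref{prop:contr} is proved.\qed

\section{Proof of Theorem \ref{thm:scaling}}\label{s:scaling}

Let $(u_t)$ be a stationary solution. It is smooth in $x$, by the smoothing recalled in Section
\ref{ss:apriori}. Put
\[
\Xi=1+\sup_{t\in[0,1]}\big(\|u_t\|_{L^\infty}+\|\nabla u_t\|_{L^1}+|W(t)|\big).
\]
Then $\E\,\Xi^r\le C_r$ for every $r$. To see this, truncate the $r$-th power of
$\sup_{[t,t+1]}(\|u\|_{L^\infty}+\|\nabla u\|_{L^1})$ at a fixed level. Its expectation does not
depend on $t$. Condition on $u_0$, apply Theorem \ref{thm:BV}, let $t\to\infty$, and then remove
the truncation.

\subsection{Sobolev norms}

We use the Gagliardo--Nirenberg inequality \cite{Nir}. For $u$ with zero mean, $1\le i\le m$ and
$1\le p\le\infty$,
\begin{equation}\label{GN}
\|\nabla^iu\|_{L^{mp/i}}\le C\|u\|_{L^\infty}^{1-i/m}\|\nabla^mu\|_{L^p}^{i/m}.
\end{equation}
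With the Leibniz rule and H\"older's inequality, it implies
\[
\|\nabla^mA(u)\|_{L^p}\le C(1+\|u\|_{L^\infty})^{\Bbbk-1}\|\nabla^mu\|_{L^p}.
\]

\begin{lemma}\label{lem:higher}
For any solution, any $m\ge1$ and $1\le p\le\infty$, we have
$\|\nabla^mu_1\|_{L^p}\le C\,\Xi^{C}\nu^{-m+1/p}$, where $C$ depends on $m$.
\end{lemma}

\begin{proof}
By interpolation we may take $p\in\{1,\infty\}$. Let $z_m(t)=\|\nabla^mv_t\|_{L^p}$. Duhamel's
formula for \eqref{veq} gives, for $0\le s<t\le1$,
\[
z_m(t)\le\frac{Cz_{m-1}(s)}{\sqrt{\nu(t-s)}}+C\Xi
+C\Xi^{\Bbbk-1}\int_s^t\frac{z_m(s')+\Xi}{\sqrt{\nu(t-s')}}\dd s' .
\]
Let $h_m=\epsilon_m\nu\,\Xi^{-2(\Bbbk-1)}$, with a small constant $\epsilon_m\le2^{-m}$, and let
$s\le1-h_m$. Multiply by $\sqrt{\nu(t-s)}$ and take the supremum over $t\in(s,s+h_m]$. The term
containing $z_m(s')$ is at most $C\sqrt{\epsilon_m}$ times the left side, so it can be absorbed.
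We obtain
\[
z_m(s+h_m)\le C\nu^{-1}\Xi^{\Bbbk-1}z_{m-1}(s)+C\Xi .
\]
Now iterate, using $\sum_mh_m\le1$. For $p=\infty$ start from $z_0\le C\Xi$, and for $p=1$ start
from $z_1\le C\Xi$.
\end{proof}

By stationarity, Lemma \ref{lem:higher} proves the upper bound in (i). It also shows that
\begin{equation}\label{Z}
Z:=1+2\|u\|_{L^\infty}+\|\nabla u\|_{L^1}+\nu\|\nabla u\|_{L^\infty}
\quad\text{satisfies}\quad\E Z^r\le C_r\ \text{ for all }r .
\end{equation}
For the lower bound, \eqref{entropy} with $\Phi=u^2$ and stationarity give
$2\nu\,\E\|\nabla u\|_{L^2}^2=\int G^2$. Also $\nu\|\nabla u\|_{L^2}^2\le Z^2$. By the
Paley--Zygmund and Chebyshev inequalities, there is an event of probability at least $c$ on which
\[
\|\nabla u\|_{L^2}^2\ge c/\nu\qquad\text{and}\qquad Z\le C .
\]
On this event $\|\nabla u\|_{L^p}\ge c\nu^{-1+1/p}$ for every $p$. For $p\ge2$ this follows by
interpolating $L^2$ between $L^1$ and $L^p$, and for $p\le2$ by interpolating it between $L^p$
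and $L^\infty$. Then \eqref{GN} with $i=1$ gives
$\|\nabla^mu\|_{L^p}\ge c\|\nabla u\|_{L^{mp}}^m\ge c\nu^{-m+1/p}$. This proves (i).

\subsection{Structure functions}\label{ss:structure}

Put $\ell_*=\max(\ell,\nu)$. For $|h|\le\ell$, the definition of $Z$ gives
\begin{equation}\label{incr}
\|D_hu\|_{L^1}\le Z\ell,\qquad\|D_hu\|_{L^\infty}\le Z\ell/\ell_* .
\end{equation}
Hence $S_p(\ell)\le C\ell^p\ell_*^{1-p}$ for $p\ge1$. By Jensen's inequality,
$S_p(\ell)\le C\ell^p$ for $p\le1$. These are the upper bounds in (ii).

\emph{The lower bound for $p\ge1$.} Let $\bar f(x)$ be the average of $f$ over the ball of radius
$\ell$ centred at $x$. By the divergence theorem,
$\nabla\bar u=\frac d\ell\int_{\Sph}e\,D_{\ell e}u\dd e$. So
\[
X:=\E\|\nabla\bar u\|_{L^2}^2\le d^2\ell^{-2}S_2(\ell).
\]
Average \eqref{eq} over balls and apply It\^o's formula to $\|\bar u\|_{L^2}^2$. Stationarity and
the identity $\int\nabla\bar u\cdot A(\bar u)\dd x=0$ give
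\[
\frac12\sum_j\|\bar q_j\|_{L^2}^2
=\nu X-\E\int\nabla\bar u\cdot\big(\overline{A(u)}-A(\bar u)\big)\dd x .
\]
The left side is at least $c$ for $\ell\le\ell_0$, if $\ell_0$ is small. Comparing both
$\overline{A(u)}$ and $A(\bar u)$ with $A(u)$, we get from \eqref{incr}
\[
\|\overline{A(u)}-A(\bar u)\|_{L^2}^2
\le CZ^{2\Bbbk-2}\sup_{|h|\le\ell}\|D_hu\|_{L^2}^2\le CZ^{2\Bbbk}\ell_* .
\]
Therefore $c\le\ell_*X+C(\ell_*X)^{1/2}$. It follows that $X\ge c/\ell_*$, and so
$S_2(\ell)\ge c\ell^2/\ell_*$.

The function $T(p)=S_p(\ell)/(\ell^p\ell_*^{1-p})$ is log-convex in $p$ by H\"older's inequality.
We have shown that $T(2)\ge c$, and that $T(p)\le C_p$ for $p\ge1$. Interpolate $2$ between $1$
and $p$ if $p>2$, and between $p$ and $3$ if $1\le p<2$. This gives $T(p)\ge c$ for each $p\ge1$.

\emph{The lower bound for $p<1$.} We may assume $q_1\not\equiv0$, so that
$\nabla q_1\not\equiv0$. After decreasing $\ell_0$, there is $c_*>0$ such that for
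$\ell\le\ell_0$ the set $\{(x,e):|D_{\ell e}q_1(x)|\ge c_*\ell\}$ has measure at least $2c_*$ in
$\T^d\times\Sph$. Choose $R\ge1$ such that $\|u_0\|_{L^\infty}+\|\nabla u_0\|_{L^1}\le R$ with
probability at least $1/2$. Put
\[
R'=2R+2,\qquad K=(1+R'/c_*)/c_*,\qquad B=1+K\|q_1\|_{C^3},
\]
and let $\tau=\tau_0$ be given by Lemma \ref{lem:short} for the standard norm. The event
$\sup_{t\le\tau}\|\eta_t-(t/\tau)Kq_1\|_{C^3}\le1$ has positive probability and is independent of
$u_0$. When both events occur, Lemma \ref{lem:short} gives
$\|\nabla(u_\tau-Kq_1)\|_{L^1}\le R'$. By Chebyshev's inequality,
$|D_{\ell e}(u_\tau-Kq_1)|\le R'\ell/c_*$ outside a set of measure $c_*$. Hence
$|D_{\ell e}u_\tau|\ge\ell$ on a set of measure at least $c_*$. Since $u_\tau$ has the invariant
law, $S_p(\ell)\ge c\ell^p$. This completes the proof of (ii).

\subsection{The energy spectrum}\label{ss:spectrum}

By \eqref{incr}, $\E\|u-\bar u\|_{L^2}^2\le C\ell$ for all $\ell>0$. The Fourier multiplier of
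$u\mapsto u-\bar u$ is bounded below on $\{|k|\ge1/\ell\}$. So for every $\rho>0$,
\[
\sum_{|k|\ge\rho}\E|\hat u(k)|^2\le\frac C\rho,\qquad
\sum_{|k|<\rho}|k|^2\,\E|\hat u(k)|^2\le C\rho ,
\]
where the second bound follows from the first by dyadic summation. The first bound gives
$E(\kappa)\le CM\kappa^{-2}$. If $\nu\le1/\kappa\le\ell_0$, then by (ii) and both bounds
\[
\frac c\kappa\le S_2(1/\kappa)\le\sum_k\min\Big(4,\frac{|k|^2}{\kappa^2}\Big)\E|\hat u(k)|^2
\le\frac C{M\kappa}+4\kappa E(\kappa).
\]
Taking $M$ large gives $E(\kappa)\ge c\kappa^{-2}$. This proves (iii), and Theorem
\ref{thm:scaling}.\qed

\appendix
\section{Proof of Corollary \ref{cor:inviscid}}\label{app}

We write $u^\nu$ and $P^\nu_t$ for the solutions and the transition semigroup with viscosity
$\nu\in[0,1]$. The following facts are taken from \cite{DV10} and \cite[Section 2]{DV15}. For
$u_0\in L^1_0$ the inviscid equation has a unique kinetic solution, and these solutions form a
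Markov process. The $L^1$ distance between two solutions driven by the same noise does not
increase, as is also the case for $\nu>0$. Finally, for smooth $u_0$ and every $t$,
$\E\|u^\nu_t-u^0_t\|_{L^1}\to0$ as $\nu\to0$.

\emph{Limit points.} Tightness follows from \eqref{Z}, since bounded subsets of $BV$ are
relatively compact in $L^1$. Let $\phi$ be bounded and Lipschitz on $L^1_0$. The functions
$P^\nu_t\phi$ are uniformly Lipschitz, and they converge to $P^0_t\phi$ on a dense set. So they
converge uniformly on compact sets. We can therefore pass to the limit in
$\int P_t^\nu\phi\dd\mu_\nu=\int\phi\dd\mu_\nu$, where $\mu_\nu$ is invariant for $P^\nu_t$.
Hence every limit point is invariant for $P^0_t$.

\emph{Moments.} Let $\mu$ be any invariant measure of $P^0_t$. The function
$\phi(u)=(\|u\|_{L^\infty}+\|\nabla u\|_{L^1})^r$ is lower semicontinuous on $L^1_0$. So it is the
increasing limit of bounded Lipschitz functions $\phi_n\ge0$. For smooth $u_0$, Theorem
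\ref{thm:BV} and the limit $\nu\to0$ give $\limsup_{t\to\infty}P^0_t\phi_n(u_0)\le C_r$. By the
contraction property this extends to all $u_0\in L^1_0$. Invariance and Fatou's lemma give
$\int\phi_n\dd\mu\le C_r$, and we let $n\to\infty$.

\emph{Scaling laws.} Sections \ref{ss:structure} and \ref{ss:spectrum} used only three facts:
the bound \eqref{Z}, the equation averaged over balls, and Lemma \ref{lem:short}. For $\nu=0$ we
drop the last term of $Z$, and \eqref{Z} has just been proved. For the other two facts, let
$u_0\in BV\cap L^\infty$. Mollify it, which increases neither norm, let $\nu\to0$, and then remove
the mollification. The solutions converge in $L^1(\Omega\times\T^d)$ at each time, and by Lemma
\ref{lem:Lp} they are bounded in every $L^p(\Omega\times\T^d)$. So the averaged equation passes to
the limit. The conclusions of Lemma \ref{lem:short} pass to the limit by lower semicontinuity. The
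proofs of (ii) and (iii) now apply with $\ell_*=\ell$.\qed

\end{document}
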